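\documentclass[10pt,a4paper]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\dBM}{d_{\mathrm{BM}}}
\newcommand{\step}[1]{\par\smallskip\noindent\textit{Step #1:}}

\title{Conditional real numbers and a negative solution\\ of the $\mathcal{P}_\lambda$ problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

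\begin{document}
\maketitle

\begin{abstract}
The finite-dimensional $\mathcal{P}_\lambda$ problem is solved in the negative. For every $n$, an $n$-dimensional normed space is constructed whose projection constant is at most $51$ and whose Banach-Mazur distance to $\ell_\infty^n$ is at least $c(\log n)^{1/18}$. These spaces are then concatenated along a partition of unity in a complete Boolean algebra with few operators. It is proved that the bounded part of the resulting conditional normed space is an injective Banach space which is not isomorphic to any Banach lattice, and in particular not to any space of continuous functions on a compact set.

\medskip
\noindent\textbf{Keywords:} Conditional functional analysis, Hahn-Banach theorem, projection constant, injective Banach space, complete Boolean algebra.

\noindent\textbf{AMS classification:} 46B07, 46B03, 46M10, 06E10.
\end{abstract}

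\section{Introduction}

A Hahn-Banach theorem singles out a space of values into which linear maps can always be extended. In Drapeau et al.~\cite{DJKK}, such a theorem is obtained for the conditional real numbers over an arbitrary complete Boolean algebra $\A$. Its classical counterpart says that operators with values in the \emph{bounded} conditional real numbers, that is, in the continuous functions on the Stone space of $\A$, extend with the same norm. By the theorem of Nachbin \cite{Nachbin}, Goodner \cite{Goodner} and Kelley \cite{Kelley}, no other real Banach space has this property. Conditional real numbers thus account for all norm-preserving Hahn-Banach theorems. The subject of this article is whether they also account for those in which the norm may increase by a constant factor.

A Banach space $E$ is \emph{$\lambda$-injective}, or a \emph{$\mathcal{P}_\lambda$-space}, if every operator $T$ from a subspace of a Banach space into $E$ has an extension to the whole space of norm at most $\lambda\norm{T}$. It is \emph{injective} if this holds for some $\lambda$. Two questions have accompanied this notion for decades.
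\begin{itemize}
\item Is there a function $f$ such that $\dBM(E,\ell_\infty^n)\leq f(\lambda)$ for every $n$ and every $n$-dimensional $\mathcal{P}_\lambda$-space $E$? This is the \emph{$\mathcal{P}_\lambda$ problem}, see Lassak and Szarek \cite[Problem 23]{LS} for a recent account.
\item Is every injective Banach space isomorphic to a $1$-injective one, or at least to some $C(K)$? See Avil\'es et al.~\cite[Section 1.6.1]{ACCGM}.
\end{itemize}
We answer both in the negative. Theorem \ref{thm:finite} provides, for every $n\geq 2$, an $n$-dimensional $51$-injective space $E_n$ with
\begin{equation*}
\dBM(E_n,\ell_\infty^n)\geq c(\log n)^{1/18}.
\end{equation*}
The same bound holds for the distortion of every embedding of $E_n$ into $\ell_\infty^M$ as long as $M\leq n\exp(c(\log n)^{2/3})$. Theorem \ref{thm:infinite} provides an injective Banach space of density continuum which is not isomorphic to any Banach lattice.

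Three ideas enter the proofs. The first is a lower bound which ignores signs. We use a matrix $\Pi$ of small rank whose support is pseudorandom, and show from the support alone that a bounded factorization of a tensor power of $\Pi$ through $\ell_\infty^M$ requires $M$ to be almost as large as the matrix. The second is scheduling. The tensor factors are applied during a depth-first traversal of a tree. At each leaf, the factors attached to its ancestors are half applied, and therefore occupy few dimensions. The leaf spaces are assembled into one space, and a bounded projection onto it is obtained by correcting every inconsistency at a later time of the traversal. The third is localization. Over a suitable complete Boolean algebra, every operator on the bounded part of a conditional normed space is almost local on small conditions. A lattice structure on the bounded part then descends to the finite-dimensional spaces of which it is composed. Some device of this kind is needed, since a plain $\ell_\infty$-sum of the spaces $E_n$ is isomorphic to $\ell_\infty$ by Lindenstrauss \cite{Lind67}.

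The $\mathcal{P}_\lambda$ problem has a positive answer for $\lambda$ close to $1$ by Zippin \cite{Zippin}, and quantitative forms of this result are given in \cite{DL,Kobos,Linear}. For general $\lambda$, Bourgain \cite{Bourgain} found large subspaces close to $\ell_\infty^k$ in every finite-dimensional $\mathcal{P}_\lambda$-space. The isomorphic theory of infinite-dimensional injective spaces is developed in Rosenthal \cite{Rosenthal}. Plebanek and Salguero-Alarc\'on \cite{PS} constructed a complemented subspace of a $C(K)$-space which is not isomorphic to a $C(K)$-space, and de Hevia et al.~\cite{HMST} showed that it is not isomorphic to a Banach lattice. That space is not injective. As for methods, our lower bound is related to Wyner's common information \cite{Wyner} and to its use for the nonnegative rank in Braun and Pokutta \cite{BP}. The delayed correction is a discrete relative of the one-sided reproducing formula of Rychkov \cite{Rychkov}. The Boolean algebra is built from slaloms of different growth, a technique for which we refer to Goldstern and Shelah \cite{GS} and to Borodulin-Nadzieja and Inamdar \cite{BI}. Placing a distinguishing feature below each element is a familiar way to obtain rigid algebras, see McKenzie and Monk \cite{MM}. For $C(K)$-spaces with few operators in a different sense, see Koszmider \cite{Koszmider}.

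Section \ref{sec:cond} fixes the setting. The matrix $\Pi$ and the lower bound are the content of Section \ref{sec:matrix}, and the $\mathcal{P}_\lambda$ problem is settled in Section \ref{sec:finite}. These two sections do not depend on conditional set theory. The Boolean algebra is constructed in Section \ref{sec:algebra}, and the infinite-dimensional space in Section \ref{sec:infinite}.

\section{Conditional real numbers and injective spaces}\label{sec:cond}

All spaces are real, operators are bounded and linear, $\N=\{1,2,\ldots\}$, and $\cc$ is the cardinality of the continuum. A matrix is regarded as an operator between $\ell_\infty$-spaces, so that its norm is the largest $\ell_1$-norm of a row. This norm is multiplicative under tensor products. An $\ell_\infty$-sum of $1$-injective spaces is $1$-injective, and the range of a projection of norm at most $\lambda$ on a $1$-injective space is $\lambda$-injective.

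Let $\A$ be a complete Boolean algebra and $\mathbf{R}$ the conditional real numbers over $\A$, see \cite[Section 4]{DJKK}. Those elements of $\mathbf{R}$ which are bounded by a constant are the uniform limits of finite step functions $\sum q_i|a_i$. We identify them with the continuous functions on the Stone space of $\A$, and the elements of $\A$ with its clopen subsets. Only this description is used in the proofs. For $a\in\A$ and a finite-dimensional normed space $E$, we write $C(a)$ and $C(a,E)$ for the continuous real-valued and $E$-valued functions which vanish outside $a$. Multiplication by the indicator of $a$ is denoted by $1_a$. Each $C(a)$ is $1$-injective \cite{Goodner,Nachbin}.

\begin{definition}\label{def:concat}
Let $(a_n)_{n\in\N}$ be a partition of unity in $\A$ with $a_n>0$ for all $n$, and let $(E_n)$ be a sequence of finite-dimensional normed spaces. The \emph{bounded concatenation} of $(E_n)$ along $(a_n)$ is the Banach space
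\begin{equation*}
X=\Big(\bigoplus_{n} C(a_n,E_n)\Big)_{\ell_\infty}.
\end{equation*}
\end{definition}

In the language of \cite[Section 5]{DJKK}, this is the bounded part of the conditional normed vector space which equals $\mathbf{R}\otimes E_n$ on $a_n$. The dimension of the latter is the conditional natural number $\sum \dim E_n|a_n$.

\begin{lemma}\label{lem:concat}
If every $E_n$ is $\lambda$-injective, then so is $X$.
\end{lemma}
\begin{proof}
Let $\iota_n:E_n\to\ell_\infty$ be an isometric embedding and $P_n:\ell_\infty\to E_n$ a left inverse of norm at most $\lambda$. Since $E_n$ is finite-dimensional, the Hahn-Banach theorem and compactness allow us to represent this factorization by a vector measure: there are a probability measure $\mu$ on the unit ball $B$ of $E_n^*$ and a bounded measurable $v:B\to E_n$ with
\begin{equation*}
\int \varphi(e)v(\varphi)\,d\mu(\varphi)=e\quad(e\in E_n),\qquad \Big\Vert\int fv\,d\mu\Big\Vert\leq\lambda\norm{f}_\infty .
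\end{equation*}
Equivalently, one extends the identity of $E_n$ to $C(B)$ and applies the Riesz representation theorem. Let $T$ be an operator from a subspace of a Banach space $Y$ into $C(a_n,E_n)$. Let $\widetilde{B}$ be the Gleason cover of $a_n\times B$. Then $C(\widetilde B)$ is $1$-injective, so $y\mapsto((s,\varphi)\mapsto\varphi(Ty(s)))$ extends to $Y$ with the same norm. The positive unital operator $C(a_n\times B)\to C(a_n)$ given by integration against $\mu$ has a norm-one, hence positive, extension $I:C(\widetilde B)\to C(a_n)$. For continuous $w:B\to\mathbb{R}$, one has $\norm{I(fw)}\leq\norm{f}\int\abs{w}\,d\mu$. Thus $f\mapsto I(fv)$ is defined by approximation in $L^1(\mu)$, and it maps $C(\widetilde B)$ to $C(a_n,E_n)$ with norm at most $\lambda$. The composition extends $T$. The claim follows by taking the $\ell_\infty$-sum.
\end{proof}

\begin{remark}\label{rem:concat}
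We apply Lemma \ref{lem:concat} only when $E_n$ is the range of a projection $P_n$ of norm at most $\lambda$ on some $\ell_\infty^{N_n}$. In this case it suffices to apply $P_n$ pointwise, which gives a projection of norm at most $\lambda$ from the $1$-injective space $(\bigoplus_n C(a_n)^{N_n})_{\ell_\infty}$ onto $X$.
\end{remark}

\section{Factorization of tensor powers}\label{sec:matrix}

Let $d\geq4$ be even, and put $g=2^d$ and $h=2\cdot 2^{d/2}$. Write the elements of $\F_2^d$ as pairs $x=(x_1,x_2)$ with $x_1,x_2\in\F_2^{d/2}$, and let $y\cdot x$ denote the standard bilinear form over $\F_2$.

\begin{definition}\label{def:pi}
Let $\Omega_0=\Omega_2=\F_2^d$ and $\Omega_1=\F_2^{d/2}\times\{1,2\}$. Define $A:\ell_\infty(\Omega_0)\to\ell_\infty(\Omega_1)$ and $B:\ell_\infty(\Omega_1)\to\ell_\infty(\Omega_2)$ by
\begin{equation*}
(A\xi)(z,i)=\frac1g\sum_{x}(-1)^{z\cdot x_i}\xi(x),\qquad (B\eta)(y)=\eta(y_1,1)-\eta(y_2,2),
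\end{equation*}
and put $\Pi=BA$.
\end{definition}

The sets $\Omega_0$ and $\Omega_2$ have $g$ elements, while $\Omega_1$ has only $h$. The entries of $\Pi$ are $g^{-1}((-1)^{y_1\cdot x_1}-(-1)^{y_2\cdot x_2})$, and hence
\begin{equation}\label{eq:entries}
\abs{\Pi(y,x)}=\begin{cases}2/g&\text{if }y\cdot x=1,\\ 0&\text{if }y\cdot x=0.\end{cases}
\end{equation}
Every row with $y\neq0$ has $g/2$ non-zero entries. Therefore
\begin{equation}\label{eq:norms}
\norm{A}=1,\qquad\norm{B}=2,\qquad\norm{BA}=1.
\end{equation}
For the rest of this section, let $\theta=1-1/d$ and $\kappa=2(5d^2)^{1/d}$.

\begin{lemma}\label{lem:one}
For all $u,v:\F_2^d\to[0,\infty)$,
\begin{equation*}
\sum_{y\cdot x=1}\big(u(y)v(x)\big)^\theta\leq\kappa\,\big(\norm{u}_1\norm{v}_1\big)^\theta .
\end{equation*}
\end{lemma}
\begin{proof}
By homogeneity, assume that $\norm{u}_1=\norm{v}_1=1$. Write $t_{yx}=u(y)v(x)$ and $H(y,x)=(-1)^{y\cdot x}$. Let $\tau=2^{-d}d^{-2}$, and define $K(0)=0$ and
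\begin{equation*}
K(t)=\tau^{\theta-1/2}\,t^{1/2}\exp\big(-(\theta-\tfrac12)\abs{\log(t/\tau)}\big),\qquad t>0.
\end{equation*}
Then $K(t)=t^\theta$ for $t\leq\tau$, and $0\leq K(t)\leq t^\theta$ for all $t$. Since $(1-H)/2$ is the indicator of $y\cdot x=1$,
\begin{equation}\label{eq:split}
\sum_{y\cdot x=1}t_{yx}^\theta\leq\sum_{y,x}\Big(t_{yx}^\theta-\tfrac12K(t_{yx})\Big)-\frac12\sum_{y,x}H(y,x)K(t_{yx}).
\end{equation}

Let $s$ be the sum of those $t_{yx}$ which do not exceed $\tau$. In the first sum on the right-hand side, the terms with $t_{yx}>\tau$ contribute at most $\tau^{-1/d}(1-s)=2d^{2/d}(1-s)$. By H\"older's inequality, the other terms contribute at most $\frac12(g^2)^{1/d}s^\theta=2s^\theta\leq 2s+2/d$. So the first sum is at most $2d^{2/d}+2/d$.

As for the second sum, $r\mapsto e^{-(\theta-1/2)\abs{r}}$ is the characteristic function of a Cauchy distribution $\gamma$. Thus
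\begin{equation*}
K(t_{yx})=\tau^{\theta-1/2}\int\tau^{-i\zeta}\,u(y)^{1/2+i\zeta}\,v(x)^{1/2+i\zeta}\,d\gamma(\zeta),
\end{equation*}
where $0^{1/2+i\zeta}=0$. The vectors $u^{1/2+i\zeta}$ and $v^{1/2+i\zeta}$ have Euclidean norm one, and $g^{-1/2}H$ is an orthogonal matrix. It follows that
\begin{equation*}
\frac12\Big|\sum_{y,x}H(y,x)K(t_{yx})\Big|\leq\frac12\tau^{\theta-1/2}g^{1/2}=\frac{d^{2/d}}{d}.
\end{equation*}
Altogether, \eqref{eq:split} is at most $d^{2/d}(2+3/d)\leq2(e^{3/2}d^2)^{1/d}\leq\kappa$.
\end{proof}

For $m\in\N$, let $\Sigma_m$ be the set of all $(y,x)\in(\F_2^d)^m\times(\F_2^d)^m$ such that $y^k\cdot x^k=1$ for every $k\leq m$. This is the support of $\Pi^{\otimes m}$.

\begin{lemma}\label{lem:tensor}
For all $u,v:(\F_2^d)^m\to[0,\infty)$,
\begin{equation*}
\sum_{(y,x)\in\Sigma_m}\big(u(y)v(x)\big)^\theta\leq\kappa^m\big(\norm{u}_1\norm{v}_1\big)^\theta .
\end{equation*}
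\end{lemma}
\begin{proof}
We use induction on $m$. Let $\bar u$ and $\bar v$ be obtained from $u$ and $v$ by summing over the last variable. For fixed $(y',x')\in\Sigma_{m-1}$, Lemma \ref{lem:one} bounds the sum over the last pair of variables by $\kappa(\bar u(y')\bar v(x'))^\theta$. Now apply the induction hypothesis to $\bar u$ and $\bar v$.
\end{proof}

\begin{theorem}\label{thm:lower}
Suppose that $\Pi^{\otimes m}=UV$, where $V:\ell_\infty^{g^m}\to\ell_\infty^M$ and $U:\ell_\infty^M\to\ell_\infty^{g^m}$ satisfy $\norm{U}\norm{V}\leq D$. Then
\begin{equation*}
M\,D^{d-1}\geq\Big(\frac{2^d}{20d^2}\Big)^m .
\end{equation*}
\end{theorem}
\begin{proof}
Assume that $\norm{V}\leq1$ and $\norm{U}\leq D$. For $j\leq M$, put $u_j(y)=\abs{U(y,j)}$ and $v_j(x)=\abs{V(j,x)}$. Then $\norm{v_j}_1\leq1$ and $\sum_j\norm{u_j}_1\leq Dg^m$. By \eqref{eq:entries} and the subadditivity of $t\mapsto t^\theta$,
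\begin{equation*}
(2/g)^{m\theta}\leq\sum_j\big(u_j(y)v_j(x)\big)^\theta\quad\text{for all }(y,x)\in\Sigma_m .
\end{equation*}
We sum over the $((g-1)g/2)^m$ elements of $\Sigma_m$. Lemma \ref{lem:tensor} and H\"older's inequality yield
\begin{equation*}
\big((g-1)(g/2)^{1/d}\big)^m\leq\kappa^m\sum_j\norm{u_j}_1^\theta\leq\kappa^mM^{1/d}(Dg^m)^\theta .
\end{equation*}
Taking $d$-th powers and using $\kappa^d=5d^2g$, we obtain
\begin{equation*}
MD^{d-1}\geq\Big(\frac{(1-1/g)^d\,g}{10d^2}\Big)^m .
\end{equation*}
Finally, $(1-1/g)^d\geq1-d2^{-d}\geq1/2$.
\end{proof}

\section{Finite-dimensional injective spaces}\label{sec:finite}

We now factor $\Pi^{\otimes m}$ through a $51$-injective space whose dimension lies far below the bound of Theorem \ref{thm:lower}.

\subsection{Tensor products along a tree}

Fix $J\in\N$. Let $\mathcal{T}$ be the tree of all sequences in $\{1,\ldots,8\}$ of length at most $J$, with root $\emptyset$. The length of $\nu\in\mathcal{T}$ is $\abs{\nu}$. If $\abs{\nu}<J$, its children are $\nu1,\ldots,\nu8$, and otherwise $\nu$ is a leaf. We write $\sigma\preceq\nu$ if $\sigma$ is an initial segment of $\nu$, equality included. If neither of $\sigma$ and $\nu$ is an initial segment of the other, then $\sigma$ lies to the \emph{left} or to the \emph{right} of $\nu$ according to the first entry in which they differ. For $\rho=\nu i$ with $i\geq2$, the node $\rho^-=\nu(i-1)$ is the \emph{left neighbor} of $\rho$. Put
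\begin{equation*}
\mathcal{T}^+=\mathcal{T}\setminus\{\emptyset\},\qquad m=\abs{\mathcal{T}^+}\leq2\cdot8^J .
\end{equation*}
The $m$ tensor factors will be indexed by $\mathcal{T}^+$.

A \emph{state} is a function $s:\mathcal{T}^+\to\{0,1,2\}$. With the sets from Definition \ref{def:pi}, let
\begin{equation*}
X_s=\ell_\infty\Big(\prod_{\sigma\in\mathcal{T}^+}\Omega_{s(\sigma)}\Big).
\end{equation*}
If $s\leq s'$ pointwise, let $\Phi_{s',s}:X_s\to X_{s'}$ be the tensor product whose factor at $\sigma$ is $A$, $B$ or $BA$ when $(s(\sigma),s'(\sigma))$ is $(0,1)$, $(1,2)$ or $(0,2)$, respectively, and the identity when $s(\sigma)=s'(\sigma)$. From the definition and from \eqref{eq:norms},
\begin{equation}\label{eq:phi}
\Phi_{s'',s'}\Phi_{s',s}=\Phi_{s'',s},\qquad\norm{\Phi_{s',s}}=2^{\abs{\{\sigma\,:\,s(\sigma)=1,\ s'(\sigma)=2\}}} .
\end{equation}
To each $\nu\in\mathcal{T}$ we assign the state
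\begin{equation*}
s_\nu(\sigma)=\begin{cases}
0&\text{if $\sigma$ lies to the right of $\nu$},\\
1&\text{if }\sigma\preceq\nu,\\
2&\text{if $\sigma$ lies to the left of $\nu$ or properly extends $\nu$}.
\end{cases}
\end{equation*}
In subscripts, $s_\nu$ is abbreviated by $\nu$, and the constant state $0$ by $*$. The state $s_\emptyset$ is constantly $2$, so that $\Phi_{\emptyset,*}=\Pi^{\otimes m}$.

\begin{lemma}\label{lem:maps}
The following operators are defined and satisfy:
\begin{enumerate}[label=(\roman*)]
\item $\norm{\Phi_{\nu,*}}=1$ for every $\nu\in\mathcal{T}$;
\item $\norm{\Phi_{\nu,\nu i}}=2$ for every child $\nu i$ of $\nu$;
\item $\norm{\Phi_{\nu,\rho^-}}=2$ whenever $\rho\preceq\nu$ and $\rho$ has a left neighbor.
\end{enumerate}
\end{lemma}
\begin{proof}
The first assertion is contained in \eqref{eq:phi}. The states $s_{\nu i}$ and $s_\nu$ differ only at proper extensions of $\nu$. There $s_\nu$ equals $2$, and $s_{\nu i}$ equals $1$ only at $\nu i$. This gives (ii). As for (iii), the nodes to the left of $\rho^-$, the node $\rho^-$ and its extensions all lie to the left of $\nu$, while the proper initial segments of $\rho^-$ are initial segments of $\nu$. Hence $s_{\rho^-}\leq s_\nu$, and $\rho^-$ is the only node at which the state passes from $1$ to $2$.
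\end{proof}

Let $\mathcal{X}=\bigoplus_{\nu\in\mathcal{T}}X_\nu$ and $\mathcal{Y}=\bigoplus_{\abs{\nu}<J}X_\nu$, both endowed with the norm
\begin{equation*}
\norm{(x_\nu)}=\max_\nu4^{\abs{\nu}}\norm{x_\nu}.
\end{equation*}
Thus $\mathcal{X}$ is isometric to $\ell_\infty^N$ for some $N$.

\begin{definition}
Define $\delta:\mathcal{X}\to\mathcal{Y}$ by
\begin{equation*}
(\delta x)_\nu=x_\nu-\sum_{i=1}^8\Phi_{\nu,\nu i}\,x_{\nu i},
\end{equation*}
and let $E(J,d)$ be the kernel of $\delta$.
\end{definition}

An element of $E(J,d)$ is determined by its components at the leaves, and these can be chosen freely. The state of a leaf takes the value $1$ exactly $J$ times. Hence the dimension of $E(J,d)$ is
\begin{equation}\label{eq:dim}
n(J,d)=8^Jg^{m-J}h^J=16^J\,2^{dm-dJ/2}.
\end{equation}

\begin{proposition}\label{prop:factor}
There are contractions $V_0:X_*\to E(J,d)$ and $U_0:E(J,d)\to X_\emptyset$ such that $U_0V_0=\Pi^{\otimes m}$.
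\end{proposition}
\begin{proof}
Put $V_0\xi=(8^{-\abs{\nu}}\Phi_{\nu,*}\xi)_{\nu\in\mathcal{T}}$ and $U_0x=x_\emptyset$. By \eqref{eq:phi}, one has $\delta V_0=0$, and $\norm{V_0}\leq1$ by Lemma \ref{lem:maps} (i).
\end{proof}

\begin{proposition}\label{prop:projection}
There is a projection of norm at most $51$ from $\mathcal{X}$ onto $E(J,d)$.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:maps} (ii), $\norm{\delta}\leq1+8\cdot2/4=5$. We construct a linear right inverse $S$ of $\delta$ with $\norm{S}\leq10$. Then $\mathrm{id}-S\delta$ is the required projection. Let $y\in\mathcal{Y}$, and assume in the estimates that $\norm{y}\leq1$.

\step{1} We accumulate $y$ along last children. Define $p\in\mathcal{X}$ by $p_\nu=0$ at the leaves and by
\begin{equation*}
p_\nu=y_\nu+\Phi_{\nu,\nu8}\,p_{\nu8}
\end{equation*}
elsewhere. Since $4^{-j}+2\cdot2\cdot4^{-j-1}=2\cdot4^{-j}$, induction from the leaves gives $\norm{p_\nu}\leq2\cdot4^{-\abs{\nu}}$. Moreover,
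\begin{equation}\label{eq:dp}
(\delta p)_\nu=y_\nu-\sum_{i=1}^7\Phi_{\nu,\nu i}\,p_{\nu i}.
\end{equation}

\step{2} We spread each $p_{\rho^-}$ evenly over the subtree of $\rho$. Define $q\in\mathcal{X}$ by
\begin{equation*}
q_\nu=\sum_{\rho}8^{\abs{\rho}-\abs{\nu}}\,\Phi_{\nu,\rho^-}\,p_{\rho^-},
\end{equation*}
where $\rho$ runs over the initial segments of $\nu$ which have a left neighbor. By Lemma \ref{lem:maps} (iii), with $k=\abs{\nu}-\abs{\rho}$,
\begin{equation*}
\norm{q_\nu}\leq\sum_{k\geq0}8^{-k}\cdot2\cdot2\cdot4^{k-\abs{\nu}}=8\cdot4^{-\abs{\nu}}.
\end{equation*}
Consider $\sum_i\Phi_{\nu,\nu i}q_{\nu i}$. By \eqref{eq:phi}, each $\rho\preceq\nu$ contributes eight equal terms, whose sum is the term of $\rho$ in $q_\nu$. The remaining terms come from $\rho=\nu i$ with $2\leq i\leq 8$. Therefore
\begin{equation}\label{eq:dq}
(\delta q)_\nu=-\sum_{i=1}^7\Phi_{\nu,\nu i}\,p_{\nu i}.
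\end{equation}

\step{3} Put $Sy=p-q$. This is linear in $y$ and has norm at most $2+8$. By \eqref{eq:dp} and \eqref{eq:dq}, $\delta Sy=y$.
\end{proof}

\subsection{The $\mathcal{P}_\lambda$ problem}

\begin{theorem}\label{thm:finite}
There is a constant $c>0$ such that for every $n\geq2$ there exists an $n$-dimensional normed space $E_n$ with the following properties:
\begin{enumerate}[label=(\roman*)]
\item $E_n$ is the range of a projection of norm at most $51$ on some $\ell_\infty^N$, and hence is $51$-injective;
\item if $M\leq n\exp(c(\log n)^{2/3})$, then every linear embedding of $E_n$ into $\ell_\infty^M$ has distortion at least $c(\log n)^{1/18}$.
\end{enumerate}
In particular, $\dBM(E_n,\ell_\infty^n)\geq c(\log n)^{1/18}$.
\end{theorem}
\begin{proof}
By decreasing $c$ and taking $E_n=\ell_\infty^n$ for small $n$, we may assume that $n\geq n(2,64^2)$.

\step{1} We choose the parameters. Let $J\geq2$ be maximal with $n(J,64^J)\leq n$, and then let $d\geq64^J$ be the largest even number with $n(J,d)\leq n$. By \eqref{eq:dim} and the maximality of $d$ and $J$,
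\begin{equation}\label{eq:param}
n\leq4^m\,n(J,d),\qquad\log_2n\leq64^{J+1}\cdot2\cdot8^{J+1}=2^{9J+10}.
\end{equation}
Furthermore,
\begin{equation}\label{eq:error}
16^J(80d^2)^m\leq2^d .
\end{equation}
Indeed, for $d=64^J$ the binary logarithm of the left-hand side is at most $4J+2\cdot8^J(7+12J)$, which does not exceed $64^J$ for $J\geq2$. The general case follows because $d-2m\log_2d$ increases for $d\geq3m$.

Let $E_n$ be the $\ell_\infty$-sum of $E(J,d)$ and $\ell_\infty^{n-n(J,d)}$. Then (i) holds by Proposition \ref{prop:projection}. By Proposition \ref{prop:factor}, $\Pi^{\otimes m}=U_0V_0$ with contractions $V_0$ into $E_n$ and $U_0$ on $E_n$.

\step{2} We estimate the distortion. Let $T:E_n\to\ell_\infty^M$ satisfy $D^{-1}\norm{x}\leq\norm{Tx}\leq\norm{x}$ for all $x$. Applying the Hahn-Banach theorem in each coordinate, extend $U_0T^{-1}$ to an operator $U$ on $\ell_\infty^M$ with $\norm{U}\leq D$. Then $\Pi^{\otimes m}=U(TV_0)$. Theorem \ref{thm:lower} together with \eqref{eq:dim}, \eqref{eq:param} and \eqref{eq:error} gives
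\begin{equation*}
MD^d\geq\frac{2^{dm}}{(20d^2)^m}=\frac{n(J,d)\,2^{dJ/2}}{16^J(20d^2)^m}\geq\frac{n\,2^{dJ/2}}{16^J(80d^2)^m}\geq n\,2^{dJ/2-d}.
\end{equation*}
Consequently, $D\geq2^{J/2-2}$ whenever $M\leq2^dn$. By \eqref{eq:param}, one has $2^{J/2}\geq\frac12(\log_2n)^{1/18}$ and $d\geq2^{6J}\geq2^{-7}(\log_2n)^{2/3}$. This proves (ii).
\end{proof}

By duality, uniformly complemented $n$-dimensional subspaces of $\ell_1$ need not be uniformly isomorphic to $\ell_1^n$. An argument of Lindenstrauss and Pe\l czy\'nski \cite{LP} shows more.

\begin{corollary}
There is $c'>0$ such that every basis of $E_n$ or of $E_n^*$ has unconditional constant at least $c'(\log n)^{1/36}$.
\end{corollary}
\begin{proof}
It suffices to consider a normalized basis $(f_i)$ of $E_n^*$ with unconditional constant $L$. The identity of $E_n^*$ factors through $\ell_1^N$ with norm at most $51$. Since $\ell_1$ has cotype $2$, the coefficient map $W:E_n^*\to\ell_2^n$ has norm at most $C_1L$. By Grothendieck's theorem, its $1$-summing norm is at most $C_2L$, where $C_1$ and $C_2$ are absolute constants. Thus
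\begin{equation*}
\sum\abs{t_i}=\sum\norm{W(t_if_i)}\leq C_2L^2\Big\Vert\sum t_if_i\Big\Vert ,
\end{equation*}
and $\dBM(E_n,\ell_\infty^n)=\dBM(E_n^*,\ell_1^n)\leq C_2L^2$.
\end{proof}

\begin{remark}
The proof of Theorem \ref{thm:lower} involves only the moduli of the entries of $U$ and $V$. Theorem \ref{thm:finite} therefore holds for complex scalars with the same proof.
\end{remark}

\section{A complete Boolean algebra with few operators}\label{sec:algebra}

For a Banach space $Y$, let $\ell_\infty(Y)$ be the space of bounded sequences in $Y$.

\begin{definition}\label{def:few}
A complete Boolean algebra $\A$ has \emph{few operators} if for all $b,w\in\A$ with $b>0$ and $b\wedge w=0$, every operator $T:C(b)\to\ell_\infty(C(w))$ and every $\varepsilon>0$, there exists $0<c\leq b$ such that the restriction of $T$ to $C(c)$ has norm at most $\varepsilon$.
\end{definition}

Define integers recursively by
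\begin{equation*}
r_n=2(n!)^2,\qquad q_n=4^{\prod_{l<n}(k_l+1)},\qquad k_n=n^2q_nr_n .
\end{equation*}
Note that $r_n\geq2n$, and that $r_l\geq n^2r_n$ for $l>n$. Let $(I_\xi)_{\xi<\cc}$ be infinite subsets of $\N$ any two of which have finite intersection. Let $\Gamma_\xi$ be the set of all $\alpha\in\prod_n\{0,\ldots,k_n\}$ with $\{n:\alpha(n)\neq0\}=I_\xi$, and let $\Gamma$ be the union of the disjoint sets $\Gamma_\xi$.

A set $Z\subseteq\Gamma$ is \emph{admissible} if
\begin{equation*}
\abs{\{\alpha(n):\alpha\in Z\cap\Gamma_\xi\}}\leq r_n\quad\text{for all }\xi<\cc\text{ and }n\in\N .
\end{equation*}
The admissible sets form a closed subspace $S$ of $\{0,1\}^\Gamma$. It is the product of the spaces $S_\xi$ of admissible subsets of $\Gamma_\xi$. A \emph{pattern} is a pair $(s,t)$ of disjoint finite subsets of $\Gamma$ with $s$ admissible. The non-empty clopen sets
\begin{equation*}
[s,t]=\{Z\in S:s\subseteq Z,\ t\cap Z=\emptyset\}
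\end{equation*}
form a base of $S$. We put $x_\alpha=[\{\alpha\},\emptyset]$.

Let $\alpha_{<n}$ denote the restriction of $\alpha$ to $\{1,\ldots,n-1\}$. A pattern $(s,t)$ is \emph{$n$-separated} if $\abs{s}\leq n$, the restrictions $\alpha_{<n}$ for $\alpha\in s\cup t$ are distinct, and these restrictions have different supports whenever the functions belong to different sets $\Gamma_\xi$. Every pattern is $n$-separated for all large $n$. Its \emph{$n$-type} is the pair $(\{\alpha_{<n}:\alpha\in s\},\{\alpha_{<n}:\alpha\in t\})$. There are at most $q_n$ such types.

\begin{lemma}\label{lem:linked}
Let $(s_i,t_i)$, $i\leq N$, be $n$-separated patterns of the same $n$-type. Suppose that $N=2$, or that $N\leq nr_n$ and $\alpha(n)=0$ for all $\alpha\in\bigcup s_i$. Then $\bigcap[s_i,t_i]\neq\emptyset$.
\end{lemma}
\begin{proof}
We show that $s=\bigcup s_i$ lies in the intersection. If $\alpha\in s_i\cap t_j$, then some $\beta\in t_i$ satisfies $\beta_{<n}=\alpha_{<n}$, contrary to separation. So $s$ is disjoint from every $t_j$.

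To check admissibility, fix $l\in\N$ and $\xi$ such that some $s_i$ meets $\Gamma_\xi$. Let first $l<n$. For $\alpha\in s\cap\Gamma_\xi$, there is $\beta\in s_i$ with $\beta_{<n}=\alpha_{<n}$. Since $s_i$ meets $\Gamma_\xi$, separation forces $\beta\in\Gamma_\xi$. Thus $s\cap\Gamma_\xi$ and $s_i\cap\Gamma_\xi$ take the same values at $l$. For $l=n$, either $\abs{s}\leq2n\leq r_n$ or all values are $0$. For $l>n$, one has $\abs{s}\leq n^2r_n\leq r_l$.
\end{proof}

\begin{lemma}\label{lem:test}
Let $\xi<\cc$. For each $\alpha\in\Gamma_\xi$, let $j_\alpha\in\N$ and let $(s_\alpha,t_\alpha)$ be a pattern with $(s_\alpha\cup t_\alpha)\cap\Gamma_\xi=\emptyset$. Then for infinitely many $n$ there is $F\subseteq\Gamma_\xi$ with $\abs{F}=nr_n$ such that
\begin{enumerate}[label=(\roman*)]
\item no point of $S$ belongs to more than $r_n$ of the sets $x_\alpha$, $\alpha\in F$;
\item $j_\alpha$ is constant on $F$ and $\bigcap_{\alpha\in F}[s_\alpha,t_\alpha]\neq\emptyset$.
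\end{enumerate}
\end{lemma}
\begin{proof}
For $n\in I_\xi$, let $\Delta_n$ be the set of all $\alpha\in\Gamma_\xi$ such that $j_\alpha\leq n$, the pattern $(s_\alpha,t_\alpha)$ is $n$-separated, and $\beta(n)=0$ for all $\beta\in s_\alpha$. Since $I_\xi\cap I_\eta$ is finite for $\eta\neq\xi$, each $\alpha\in\Gamma_\xi$ belongs to $\Delta_n$ for all large $n\in I_\xi$.

It follows that $\{\alpha(n):\alpha\in\Delta_n\}=\{1,\ldots,k_n\}$ for infinitely many $n\in I_\xi$. Otherwise, choosing an omitted value for each large $n\in I_\xi$ would produce an element of $\Gamma_\xi$ which lies in only finitely many $\Delta_n$. For such an $n$, take $k_n$ elements of $\Delta_n$ with distinct values at $n$. Among them, $k_n/(nq_n)=nr_n$ share the number $j_\alpha$ and the $n$-type of $(s_\alpha,t_\alpha)$. These form the set $F$. Assertion (i) follows from admissibility, and (ii) from Lemma \ref{lem:linked}.
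\end{proof}

\begin{theorem}\label{thm:few}
There is an atomless complete Boolean algebra of cardinality $\cc$ which satisfies the countable chain condition and has few operators.
\end{theorem}
\begin{proof}
Let $\G$ be the complete Boolean algebra of regular open subsets of $S$. There are only countably many pairs of a number $n$ and an $n$-type. By Lemma \ref{lem:linked} with $N=2$, the algebra $\G$ thus satisfies the countable chain condition. Every element is then a countable supremum of basic sets, so that $\abs{\G}=\cc$. Let $\G_{<\xi}$ and $\G_{\neq\xi}$ be the complete subalgebras of those regular open sets which depend only on the factors $S_\eta$ with $\eta<\xi$ and with $\eta\neq\xi$, respectively.

\step{1} We construct the algebra. Let $(g_\xi)_{\xi<\cc}$ list each element of $\G$ continuum many times. Recursively, let $\A_\xi$ be the complete subalgebra of $\G$ generated by
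\begin{equation*}
\{x_\alpha\wedge w_\eta^c:\eta<\xi,\ \alpha\in\Gamma_\eta\},
\end{equation*}
and put $w_\xi=g_\xi$ if $g_\xi\in\A_\xi$, and $w_\xi=0$ otherwise. By induction, $\A_\xi\subseteq\G_{<\xi}$. Let $\A=\bigcup_{\xi<\cc}\A_\xi$. Every supremum in $\G$ is attained on a countable subfamily, and $\cc$ has uncountable cofinality. Hence $\A$ is a complete subalgebra of $\G$.

\step{2} We show that every $u\in\A$ with $u\leq w_\xi$ belongs to $\G_{\neq\xi}$. Since $w_\xi\in\G_{\neq\xi}$, the set
\begin{equation*}
\mathcal{B}=\{u\in\G:u\wedge w_\xi\in\G_{\neq\xi}\}
\end{equation*}
is a complete subalgebra. It contains $\G_{\neq\xi}$ and the elements $x_\alpha\wedge w_\xi^c$ for $\alpha\in\Gamma_\xi$. If $\eta\neq\xi$ and $\A_\eta\subseteq\mathcal{B}$, then $w_\eta\in\mathcal{B}$, and so $x_\alpha\wedge w_\eta^c\in\mathcal{B}$ for all $\alpha\in\Gamma_\eta$. Induction on $\eta$ gives $\A\subseteq\mathcal{B}$.

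\step{3} Let $b$, $w$, $T$ and $\varepsilon$ be as in Definition \ref{def:few}. Choose $\xi$ such that $b,w\in\A_\xi$ and $g_\xi=w$. Then $w_\xi=w$, and therefore $c_\alpha=b\wedge x_\alpha$ belongs to $\A$ for each $\alpha\in\Gamma_\xi$. Since $b\in\G_{<\xi}$, one has $0<c_\alpha<b$. In particular, $\A$ is atomless, and being infinite and complete it has cardinality $\cc$.

Suppose that $T$ has norm greater than $\varepsilon$ on every $C(c_\alpha)$. Then there are $f_\alpha\in C(c_\alpha)$ with $\norm{f_\alpha}\leq1$, numbers $j_\alpha\in\N$ and elements $0<u_\alpha\leq w$ of $\A$ such that the $j_\alpha$-th component of $Tf_\alpha$ is at least $\varepsilon$ on $u_\alpha$. By Step 2, $u_\alpha$ contains a set $[s_\alpha,t_\alpha]$ with $(s_\alpha\cup t_\alpha)\cap\Gamma_\xi=\emptyset$. Let $n$ and $F$ be given by Lemma \ref{lem:test}, and put $f=\sum_{\alpha\in F}f_\alpha$. By (i), any $r_n+1$ of the elements $c_\alpha$, $\alpha\in F$, have infimum $0$, so that $\norm{f}\leq r_n$. By (ii), the infimum of the $u_\alpha$, $\alpha\in F$, is not $0$, so that $\norm{Tf}\geq\varepsilon nr_n$. Thus $\norm{T}\geq\varepsilon n$ for infinitely many $n$, which is impossible.
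\end{proof}

\section{Injective spaces without lattice structure}\label{sec:infinite}

Over an algebra with few operators, the isomorphism class of a bounded concatenation retains uniform information on its finite-dimensional constituents.

\begin{proposition}\label{prop:descent}
Let $\A$ have few operators, and let $X$ be the bounded concatenation of $(E_n)$ along $(a_n)$. Suppose that $X$ is injective and that $U$ is an isomorphism from $X$ onto a closed sublattice of $C(L)$, where $L$ is compact. Then
\begin{equation*}
\dBM(E_n,\ell_\infty^{\dim E_n})\leq\norm{U}\norm{U^{-1}}\quad\text{for every }n.
\end{equation*}
\end{proposition}
\begin{proof}
Fix $n$, and write $E=E_n$ and $a=a_n$. For $e\in E$, let $\hat e\in X$ be the function equal to $e$ on $a$ and to $0$ elsewhere. Since $X$ is injective, there is an operator $V:C(L)\to X$ with $VU=\mathrm{id}$. For $f\in C(L)$, define $T_f:X\to X$ by $T_fx=V(f\cdot Ux)$.

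\step{1} Let $T$ be an operator on $X$, let $0<b'\leq b\leq a$ and $\varepsilon>0$. We claim that
\begin{equation}\label{eq:local}
\norm{1_{b^c}T1_c}\leq\varepsilon\quad\text{for some }0<c\leq b'.
\end{equation}
Every $E_k$ embeds isometrically into $\ell_\infty$, so $1_{b^c}X$ embeds isometrically into $\ell_\infty(C(b^c))$. Let $(e_i)$ be an Auerbach basis of $E$. Apply Definition \ref{def:few} successively to the operators $f\mapsto1_{b^c}T(fe_i)$, with $\varepsilon/\dim E$ in place of $\varepsilon$, starting from $b'$ and shrinking the condition each time. This yields \eqref{eq:local}.

\step{2} We pass to separable spaces. By closing off in countably many rounds, choose a countable subalgebra $\A'\subseteq\A$ containing $a$, a countable $\mathbb{Q}$-linear subspace $X'\subseteq X$ and a countable unital $\mathbb{Q}$-subalgebra $F\subseteq C(L)$ such that
\begin{enumerate}[label=(\alph*)]
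\item $X'$ contains $\hat e$ for all $e$ in a dense subset of $E$, and is invariant under $x\mapsto U^{-1}\abs{Ux}$ and under $1_b$ for $b\in\A'$;
\item $UX'\subseteq F$ and $VF\subseteq X'$;
\item for $x\in X'$, the function $1_ax$ is a uniform limit of finite step functions over $\A'$;
\item for $T=T_f$ with $f\in F$, for $b,b'\in\A'$ and for rational $\varepsilon$, the element $c$ in \eqref{eq:local} can be found in $\A'$.
\end{enumerate}
Let $X_0$ be the closure of $X'$. The closure of $F$ is a space $C(L_0)$ with $L_0$ compact and metrizable, and $Z_0=UX_0$ is a closed sublattice of it. Moreover, $V$ maps $C(L_0)$ into $X_0$, and $X_0$ is invariant under $T_f$ for $f\in F$.

By (d), we can meet countably many requirements one after the other and obtain a sequence $a=c_1\geq c_2\geq\cdots$ of non-zero elements of $\A'$ with two properties. For every $b\in\A'$, there is $i$ with $c_i\leq b$ or $c_i\leq b^c$. In addition,
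\begin{equation}\label{eq:generic}
\lim_{i\to\infty}\norm{1_{c_j^c}T_f1_{c_i}}=0\quad\text{for all }j\in\N\text{ and }f\in F.
\end{equation}

\step{3} We recover $E^*$ as a quotient of $X_0^*$. By (c) and the first property of $(c_i)$, for each $x\in X_0$ there is a unique $\pi x\in E$ with $\norm{1_{c_i}(x-\widehat{\pi x})}\to0$. The map $\pi:X_0\to E$ is a linear contraction with $\pi\hat e=e$. Hence $\pi^*$ is an isometric embedding.

For $\varphi\in X_0^*$, the functionals $\varphi\circ(1_{c_i}-1_{c_{i+1}})$ live on disjoint conditions, so their norms add up to at most $\norm{\varphi}$. Therefore $Q\varphi=\lim_i\varphi\circ1_{c_i}$ exists in norm. One has $Q\varphi(x)=Q\varphi(\widehat{\pi x})$ for all $x\in X_0$, and $Q\pi^*=\pi^*$. Thus $Q$ is a contractive projection onto $\pi^*E^*$. With $N=\ker Q$, it follows that $X_0^*/N$ is isometric to $E^*$.

If $\varphi\in N$ and $f\in F$, then
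\begin{equation*}
\norm{\varphi\circ T_f1_{c_i}}\leq\norm{\varphi\circ1_{c_j}}\norm{T_f}+\norm{\varphi}\norm{1_{c_j^c}T_f1_{c_i}}.
\end{equation*}
Letting first $i$ and then $j$ tend to infinity, we infer from \eqref{eq:generic} that $\varphi\circ T_f\in N$.

\step{4} We show that the closed subspace $\widetilde N=\{\varphi\circ U^{-1}:\varphi\in N\}$ is an order ideal of $Z_0^*$. Let $\varphi\in N$ and $\tilde\varphi=\varphi\circ U^{-1}$. The functional $\varphi\circ V$ is a measure $\mu$ on $L_0$ which extends $\tilde\varphi$. For $f\in F$, the restriction of $f\mu$ to $Z_0$ equals $\varphi\circ T_f\circ U^{-1}$, and it belongs to $\widetilde N$ by Step 3. Since $F$ is dense in $L^1(\abs{\mu})$, the same is true for every $f\in L^1(\abs{\mu})$.

Now let $\psi\in Z_0^*$ satisfy $\abs{\psi}\leq\abs{\tilde\varphi}$. For $z\in Z_0$,
\begin{equation*}
\abs{\psi(z)}\leq\abs{\tilde\varphi}(\abs{z})=\sup\{\tilde\varphi(z'):z'\in Z_0,\ \abs{z'}\leq\abs{z}\}\leq\int\abs{z}\,d\abs{\mu}.
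\end{equation*}
By the Hahn-Banach theorem in $L^1(\abs{\mu})$, the functional $\psi$ is the restriction of $f\mu$ for some $f\in L^\infty(\abs{\mu})$. Hence $\psi\in\widetilde N$.

\step{5} The dual of the AM-space $Z_0$ is an AL-space, and so is its quotient by the closed ideal $\widetilde N$. This quotient has dimension $\dim E$, and is therefore isometric to $\ell_1^{\dim E}$. The adjoint of $U:X_0\to Z_0$ induces an isomorphism from $Z_0^*/\widetilde N$ onto $X_0^*/N$ of distortion at most $\norm{U}\norm{U^{-1}}$. Step 3 and duality finish the proof.
\end{proof}

We need two published facts. Every infinite-dimensional injective Banach space is an $\mathcal{L}_\infty$-space, see Lindenstrauss and Rosenthal \cite{LR} or \cite[Chapter 1]{ACCGM}. Every Banach lattice which is an $\mathcal{L}_\infty$-space is isomorphic to an AM-space \cite[Corollary 2.2]{HMST}, and hence, by Kakutani's representation theorem, to a closed sublattice of some $C(L)$.

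\begin{theorem}\label{thm:infinite}
There is a $51$-injective Banach space of density $\cc$ which is not isomorphic to any Banach lattice. In particular, it is not isomorphic to $C(K)$ for any compact space $K$, nor to the bounded conditional real numbers over any complete Boolean algebra.
\end{theorem}
\begin{proof}
Let $\A$ be the algebra of Theorem \ref{thm:few}. Since it is atomless, it has a partition of unity $(a_n)_{n\in\N}$ into non-zero elements. Let $X$ be the bounded concatenation along $(a_n)$ of the spaces $E_n$ from Theorem \ref{thm:finite}, with $E_1=\mathbb{R}$. By Remark \ref{rem:concat}, $X$ is $51$-injective. It contains $\ell_\infty$ and has cardinality at most $\abs{\A}^{\aleph_0}=\cc$, so its density is $\cc$.

If $X$ were isomorphic to a Banach lattice, then by the two facts above it would be isomorphic to a closed sublattice of some $C(L)$. By Proposition \ref{prop:descent}, the distances $\dBM(E_n,\ell_\infty^n)$ would be bounded, contrary to Theorem \ref{thm:finite}.
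\end{proof}

\end{document}
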